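\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\LD}{\operatorname{LD}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rates of mixing on surfaces]{Smooth area preserving surface diffeomorphisms with exact polynomial or exponential rates of mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact connected surface, orientable or not and possibly with boundary, admits an area preserving $C^\infty$ Bernoulli diffeomorphism with non-zero Lyapunov exponents and polynomial decay of correlations. We find the leading term of the correlations for all H\"older observables. The exponent of decay can be taken equal to $5$, which is the best possible in the presence of a non-hyperbolic periodic point. In finite smoothness it can be any positive number. We also obtain the Central Limit Theorem, sharp large deviation bounds, and a unique, exponentially mixing measure of maximal entropy. Finally, we show that every closed surface of negative Euler characteristic admits a real analytic area preserving diffeomorphism with exponential decay of correlations with respect to area.
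\end{abstract}
\maketitle

\section{Introduction}

In its strong form, the \emph{smooth realization problem} fixes a compact manifold and a list of stochastic properties, and asks for a volume preserving diffeomorphism of this manifold which has all of them. For qualitative properties the topology is no obstacle. Ergodic $C^\infty$ examples go back to Anosov and Katok \cite{AK}. Katok \cite{K} built Bernoulli diffeomorphisms with non-zero Lyapunov exponents on surfaces, and the work of Brin, Feldman and Katok \cite{BFK} and of Dolgopyat and Pesin \cite{DP} settled all higher dimensions. None of these theorems provides a rate of mixing.

On the torus, polynomial rates for smooth area preserving maps with a neutral fixed point were obtained by Liverani and Martens \cite{LM}, and sharp ones by Eslami and Liverani \cite{EL}. Pesin, Senti and Shahidi \cite{PSS} treated all compact oriented surfaces. Their diffeomorphisms are of class $C^{1+\beta}$, their upper and lower bounds on correlations have different exponents, and the lower bound concerns observables with restricted support. Veconi \cite{V} gave a version of this result for $C^{2+\eps}$ models of pseudo-Anosov maps, again with a gap between the exponents.

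Less is known about exponential mixing, which implies the Bernoulli property \cite{DKR}. Whether it can be realized on every manifold is a question of Dolgopyat and Pesin; see \cite{Ou}, where homeomorphisms are constructed on some manifolds of dimension at least four. Jiang and Zhang \cite{JZ} recently found a smooth exponentially mixing flow on $\T^3$. As far as we know, the torus was the only closed surface known to carry an exponentially mixing area preserving diffeomorphism.

We prove two theorems. The first raises the smoothness in \cite{PSS,V} to $C^\infty$, covers all compact surfaces, and replaces the two bounds by an asymptotic formula valid for all H\"older observables. The second answers the question on exponential mixing, with a real analytic map, for every closed surface except the sphere, the projective plane and the Klein bottle. These three cases remain open.

As in \cite{K,PSS}, we slow down a toral automorphism near four fixed points and pass to the sphere. We choose the slow down so that near these points the sphere map is generated by a polynomial Hamiltonian, such as the cusp $\zeta^2-\xi^3$. A choice of this kind was made by Gerber and Katok \cite{GK} at singularities with three or more prongs. The loss of smoothness in \cite{PSS} occurs when a disk is mapped onto the surface, and we avoid this step. Instead we create handles, cross-caps and holes by blowing up hyperbolic fixed points. This surgery is due to Katok and Lewis \cite{KL}; see also \cite{BT}. Our observation is that it does not affect rates of mixing, so that applying it to the automorphism itself gives the second theorem. A similar transfer through a singular conjugacy is used for flows in \cite{JZ}.

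To study the slow down map we use its first integral, an idea that gave precise tail estimates for almost Anosov systems in \cite{BrT,Br}. It yields an explicit formula for the first return map, written in the implicit form of \cite{PY}, from which hyperbolicity, bounded distortion and the tail of the return time follow. We then apply the operator renewal theorem of Sarig \cite{S1} and Gou\"ezel \cite{G1}, splitting orbits near their first and last returns as in \cite{G2}. For earlier sharp bounds for invertible maps see \cite{BMT}, and for large deviations see \cite{Me}.

Section 2 fixes the terminology and Section 3 contains the statements. The slow down map is defined in Section 4. Its first return map, the tail of the return time and the correlations are studied in Sections 5, 6 and 7. In Section 8 we pass to an arbitrary surface, and in Section 9 we finish the proofs.

\section{Definitions and notations}

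A \emph{surface} is a compact connected smooth two-dimensional manifold, which may be non-orientable and may have boundary. An \emph{area} is a probability measure with a smooth positive density. For $0<\rho\le1$, $C^\rho$ is the space of $\rho$-H\"older functions, with norm $\|\cdot\|_\rho$. Let $f$ preserve a probability measure $m$, and write $\bar h=\int h\,dm$ and $S_nh=\sum_{j<n}h\circ f^j$. The letter $C$ denotes constants which may change from line to line.

\subsection{The Bernoulli property and Lyapunov exponents}
The system $(f,m)$ is \emph{Bernoulli} if it is isomorphic to a Bernoulli shift. It has \emph{non-zero Lyapunov exponents} if at almost every point one exponent is positive and the other is negative.

\subsection{Decay of correlations}
Put $\Cor_n(h_1,h_2)=\int (h_1\circ f^n)\,h_2\,dm-\bar h_1\bar h_2$. We say that $(f,m)$ has \emph{exponential decay of correlations of all orders} if for every $\rho$ and $k\ge2$ there are $C,\gamma>0$ such that for all $h_i\in C^\rho$ and $n_1<\dots<n_k$,
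$$
\Big|\int\prod_{i=1}^k h_i\circ f^{n_i}\,dm-\prod_{i=1}^k\bar h_i\Big|\le Ce^{-\gamma\min_i(n_{i+1}-n_i)}\prod_{i=1}^k\|h_i\|_\rho .
$$

\subsection{The Central Limit Theorem}
The \emph{CLT} holds if for every H\"older function $h$ the series $\sigma^2=\Cor_0(h,h)+2\sum_{n\ge1}\Cor_n(h,h)$ converges and $n^{-1/2}(S_nh-n\bar h)$ converges in law to $N(0,\sigma^2)$. We allow $\sigma=0$.

\subsection{Large deviations}
We write $\LD_n(h,\eps)=m(|S_nh-n\bar h|>\eps n)$.

\section{Main Results}

Consider the set
$$
\mathcal S=\Big\{\frac{k+l}{kl-k-l}:\ k,l\in\Z,\ k\ge2,\ l\ge3,\ l\text{ odd}\Big\}.
$$
It contains $5$, $\frac73$, $2$, $1$ and arbitrarily small numbers.

\begin{thm}\label{main}
Let $M$ be a surface with area $m$ and let $s>0$. There is an area preserving diffeomorphism $f$ of $M$, of class $C^\infty$ if $s\in\mathcal S$ and of class $C^r$ for all $r<1+\frac2s$ in any case, such that for every $0<\rho\le1$:
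\begin{enumerate}
\item $(f,m)$ is Bernoulli;
\item $(f,m)$ has non-zero Lyapunov exponents;
\item there are fixed points $p_1,\dots,p_4$ and $c>0$, independent of $\rho$, and there are $C,\delta>0$, such that for all $h_1,h_2\in C^\rho$ and $n\ge1$,
$$
\Big|\Cor_n(h_1,h_2)-\frac c{n^{s}}\sum_{i=1}^4\big(h_1(p_i)-\bar h_1\big)\big(h_2(p_i)-\bar h_2\big)\Big|\le\frac{C\|h_1\|_\rho\|h_2\|_\rho}{n^{s+\delta}};
$$
\item if $s>1$, the CLT holds; if $s>2$, then $\sigma=0$ exactly when $h-\bar h=g\circ f-g$ for some $g\in L^2$;
\item for $h\in C^\rho$ and $\eps>0$ we have $\LD_n(h,\eps)\le C(h,\eps)n^{-s}$; if $|h(p_i)-\bar h|>\eps$ for some $i$, then $\LD_n(h,\eps)\ge\frac c2n^{-s}$ for all large $n$;
\item $f$ has a unique measure of maximal entropy (MME), and this measure is Bernoulli, has non-zero Lyapunov exponents, has exponential decay of correlations of all orders, and satisfies the CLT.
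\end{enumerate}
\end{thm}

The leading coefficient in (3) is non-zero for an open and dense set of pairs $(h_1,h_2)$. If $h_1$ and $h_2$ vanish at the points $p_i$, it equals $4c\,\bar h_1\bar h_2$.

\begin{thm}\label{expo}
Let $M$ be the torus or a closed surface of negative Euler characteristic, or be obtained from one of these by removing finitely many disks. Let $m$ be an area on $M$. There is an area preserving $C^\infty$ diffeomorphism $f$ of $M$ such that:
\begin{enumerate}
\item $f$ and $m$ are real analytic for some compatible analytic structure on $M$;
\item $(f,m)$ is Bernoulli and has non-zero Lyapunov exponents;
\item $(f,m)$ has exponential decay of correlations of all orders;
\item the CLT holds, and $\LD_n(h,\eps)$ decays exponentially for every H\"older function $h$ and every $\eps>0$;
\item $m$ is the unique MME.
\end{enumerate}
\end{thm}

The largest element of $\mathcal S$ is $5$. The next statement shows that no smooth construction based on neutral periodic points can do better.

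\begin{prop}\label{five}
Let $f$ be an area preserving $C^2$ diffeomorphism of a closed surface with a non-hyperbolic periodic point. Suppose that for every $\rho$ we have $|\Cor_n(h_1,h_2)|\le C_\rho\|h_1\|_\rho\|h_2\|_\rho\,n^{-s}$ for all $h_1,h_2\in C^\rho$ and $n\ge1$. Then $s\le5$.
\end{prop}

\section{A slow down map of the $2$-torus}

\subsection{The automorphism and its Markov partition}\label{aut}
Let $A$ be a power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ which is congruent to the identity modulo a large even integer and whose larger eigenvalue is $\lambda\ge4$. Put $\kappa=\log\lambda$. Near a fixed point we use orthonormal coordinates $z=(x,y)$ in which $A(x,y)=(\lambda x,\lambda^{-1}y)$.

Let $\Sigma_0=\{p_1,\dots,p_4\}$ be the set of points of $\T^2$ with $p=-p$. Let $\Sigma_1=-\Sigma_1$ be a set of further fixed points, whose cardinality will be dictated by $M$ in Section 8, and put $\Sigma=\Sigma_0\cup\Sigma_1$. Choose two distinct fixed points $z_0,z_1\notin\Sigma$.

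Translate the Adler--Weiss partition \cite{AW} to $z_0$ and refine it. This gives a Markov partition into small Euclidean rectangles $R_a=I_a^u\times I_a^s$ whose sides lie on the stable and unstable lines of $z_0$. Its transition matrix is primitive with spectral radius $\lambda$, and Lebesgue measure corresponds to the Parry measure. Each $p\in\Sigma$ is interior to a rectangle, denoted $R_p$. We take the partition so fine that $R_p$, its predecessors and its successors lie in a coordinate disk about $p$, these disks being disjoint and missing $z_0$ and $z_1$.

Fix $\eps_0>0$ with $[-\eps_0,\eps_0]^2\subset R_p$ for all $p\in\Sigma$. Let $\Lambda$ be the union of the rectangles other than the $R_p$.

\subsection{Local models}
Set $\alpha=1/(s+1)$. We use one of the functions
\begin{equation}\label{model}
H(\xi,\zeta)=\zeta^k-\xi^l\quad\text{or}\quad H(\xi,\zeta)=\zeta\,(\xi^2+\zeta^2)^{\frac12+\frac1s},
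\end{equation}
the first if $s=\frac{k+l}{kl-k-l}\in\mathcal S$ and the second otherwise. In both cases $H$ is smooth without critical points off the origin, and it has exactly two zeros on the unit circle $S^1$. Moreover,
$$
H\circ D_t=tH,\qquad D_t(\xi,\zeta)=(t^{w_1}\xi,t^{w_2}\zeta),\qquad w_1+w_2=1-\alpha,
$$
where $(w_1,w_2)=(\frac1l,\frac1k)$ in the first case and $w_1=w_2=\frac s{2s+2}$ in the second.

\begin{lem}\label{Psi}
There is an even smooth map $\Psi$ which induces a diffeomorphism of $(\R^2\setminus0)/\pm$ onto $\R^2\setminus0$ and satisfies
$$
H(\Psi(x,y))=xy,\qquad \Psi(tz)=D_{t^2}\Psi(z)\quad(t>0).
$$
The function $q_0=|\det d\Psi|$ is smooth, positive, even and homogeneous of degree $-2\alpha$.
\end{lem}

\begin{proof}
The curves $t\mapsto D_tw$ cross $S^1$ once and transversally. At a zero of $H$ the differential $dH\neq0$ vanishes along such a curve, so both zeros of $H|S^1$ are simple. Choose a diffeomorphism $\gamma:\R/2\pi\Z\to S^1$ such that $H(\gamma(\phi))$ has the sign of $\sin\phi$. Then $\omega(\phi)=\sin\phi/(2H(\gamma(\phi)))$ extends to a smooth positive function. Put
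$$
\Psi(r\cos\vartheta,r\sin\vartheta)=D_{r^2\omega(2\vartheta)}\,\gamma(2\vartheta).
$$
Then $H\circ\Psi=\frac12r^2\sin2\vartheta=xy$. The homogeneity of $q_0$ follows from $\det D_{t^2}=t^{2-2\alpha}$.
\end{proof}

\subsection{The definition of the slow down map}
Choose $r_0<\lambda^{-2}\eps_0$ so small that $q_0\ge1$ for $|z|\le r_0$. Let $\chi$ be a smooth non-increasing function of $|z|$, equal to $1$ for $|z|\le r_0/2$ and to $0$ for $|z|\ge r_0$. Define
$$
q=1+\chi\,(q_0-1)
$$
near each point of $\Sigma_0$, and $q=1$ elsewhere. Then $q\ge1$, and in each coordinate disk $q$ is non-increasing along rays.

In the coordinates at $p\in\Sigma$, the time-one map of the vector field
\begin{equation}\label{field}
q^{-1}\kappa\,(x\partial_x-y\partial_y)
\end{equation}
coincides with $A$ for $|z|\ge\lambda r_0$. Replacing $A$ by this map for $|z|<\lambda r_0$, we obtain a homeomorphism $G$ of $\T^2$. It is a $C^\infty$ diffeomorphism off $\Sigma_0$, commutes with $z\mapsto-z$, and preserves the probability measure $d\nu=Z^{-1}q\,dx\,dy$, where $Z$ is a normalizing constant. Since $A^{-1}G$ is supported in the interiors of the $R_p$, we have $G(R_a)=A(R_a)$ for every $a$.

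The flow of \eqref{field} preserves $E=xy$. Parametrize the two branches of $\{xy=E\}$ by $\pm z(E,v)$, where
$$
z(E,v)=\sqrt{|E|}\,\big(e^{\kappa v},\ \operatorname{sgn}(E)e^{-\kappa v}\big).
$$
If $t$ is the time of the flow, then $dt=q\,dv$ along a branch, and
\begin{equation}\label{Et}
q\,dx\,dy=\kappa\,dE\,dt
\end{equation}
in each quadrant. The \emph{delay} at $p$ is
$$
\Theta(E)=\int_\R\big(q(z(E,v))-1\big)\,dv,\qquad E\ne0.
$$
It vanishes identically if $p\in\Sigma_1$. Write $\mathsf D=E\,\partial_E$.

\begin{lem}\label{delay}
We have $\mathsf Dq\le0$, $\Theta\ge0$, $\mathsf D\Theta\le0$, and $\Theta(E)=0$ for $|E|\ge r_0^2/2$. If $p\in\Sigma_0$, there are $c_\pm>0$ such that, as $E\to0^\pm$,
$$
\mathsf D^j\Theta(E)=(-\alpha)^jc_\pm|E|^{-\alpha}+O\big(\log(1/|E|)\big),\qquad j=0,1,2.
$$
\end{lem}

\begin{proof}
At fixed $v$, the operator $\mathsf D$ is half the Euler derivative $x\partial_x+y\partial_y$. Together with $|z|^2\ge2|E|$, this gives the first sentence. Next, $q-1=q_0-w$ with $w=\chi+(1-\chi)q_0$. By homogeneity, $\int q_0\,dv=c_\pm|E|^{-\alpha}$. The functions $\mathsf D^jw$ are bounded by $C\min(1,|z|^{-2\alpha})$, whose integral in $v$ is $O(\log(1/|E|))$.
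\end{proof}

\subsection{Observables}
Let $\mathcal H^\rho$ be the space of functions $h$ on $\T^2\setminus\Sigma$ for which there is a constant $B$ with
$$
|h|\le B,\qquad |h(z)-h(\tilde z)|\le B\Big(\frac{d(z,\tilde z)}{d(z,\Sigma)}\Big)^\rho .
$$
The least such $B$ is denoted by $\|h\|$. We will see that H\"older functions on $M$ pull back to this space.

\section{Proof of Theorem \ref{main}: representing the first return map}

Let $\mathcal X$ be the set of points whose $G$-orbit avoids the sides of the rectangles and visits $\Lambda$ infinitely often in both the past and the future. Any other orbit converges, in one time direction, to a point of $\Sigma\cup\{z_0\}$. By Poincar\'e recurrence, every non-atomic invariant probability measure is carried by $\mathcal X$.

Let $\tau$ be the first return time to $\Lambda$, let $F=G^\tau$, and let $\tau_k$ be the time of the $k$-th return. Form a graph whose vertices are the rectangles in $\Lambda$ and whose edges from $a$ to $b$ are the admissible words $e=a\,p^{n-1}b$ with $n\ge1$ and $p\in\Sigma$. Put $\tau(e)=n$. This graph has finitely many vertices and is strongly connected. It has a loop with $\tau=1$ at the rectangle containing $z_1$. Let $\Omega$ and $\Omega^+$ be the spaces of two-sided and one-sided paths, and denote the shift again by $F$.

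\subsection{The branches of $F$}

\begin{lem}\label{cross}
For each edge $e$ from $a$ to $b$ there is a smooth map
$$
(P_e,Q_e):I_b^u\times I_a^s\to I_a^u\times I_b^s
$$
such that $z=(P_e(x',y),y)$ follows the word $e$ and $G^{\tau(e)}z=(x',Q_e(x',y))$. Every point which follows $e$ through the interiors of the rectangles is of this form. Moreover, uniformly in $e$:
\begin{enumerate}
\item $\partial_{x'}P_e=\partial_yQ_e=:J$ lies in $(0,\frac14]$, while $U:=\partial_yP_e$ and $W:=\partial_{x'}Q_e$ lie in $[-\frac14,\frac14]$;
\item $\log J$, $U$ and $W$ are Lipschitz;
\item if $z,\tilde z$ correspond to $(x',y),(\tilde x',\tilde y)$ and $0\le j<\tau(e)$, then
$$
d(G^jz,G^j\tilde z)\le C\,d(G^jz,\Sigma)\,\big(|x'-\tilde x'|+|y-\tilde y|\big).
$$
\end{enumerate}
\end{lem}

\begin{proof}
If $\tau(e)=1$, then $G=A$ on $R_a$, and the claims hold with $J=\lambda^{-1}$ and $U=W=0$. Let $e=ap^{n-1}b$ with $n\ge2$, and use the coordinates at $p$. The Markov property gives
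\begin{equation}\label{markov}
\lambda^{-1}I_p^u\subset I_a^u,\quad\lambda^{-1}I_a^s\subset I_p^s,\quad\lambda^{-1}I_b^u\subset I_p^u,\quad\lambda^{-1}I_p^s\subset I_b^s .
\end{equation}
Since $a,b\ne p$, we have $|y|\ge\eps_0$ on $I_a^s$ and $|x'|\ge\eps_0$ on $I_b^u$.

Suppose that $z=(x,y)$ follows $e$ and arrives at $z'=(x',y')$. Both points lie on one branch of $\{xy=E\}$, with $E\ne0$, and the part of this branch where $q>1$ lies between them. Hence $n=\kappa^{-1}\log(x'/x)+\Theta(E)$. With $u=x'y$, this reads
\begin{equation}\label{key}
u=E\,\lambda^{\,n-\Theta(E)}.
\end{equation}
By Lemma \ref{delay}, the right-hand side is a diffeomorphism of each open half-line onto itself. Its inverse $E=E_n(u)$ satisfies
$$
\eta:=\frac{d\log|E|}{d\log|u|}=\frac1{1-\kappa\,\mathsf D\Theta(E)}\in(0,1].
$$
Therefore $x=P_e(x',y)$ and $y'=Q_e(x',y)$, where
$$
P_e(x',y)=\frac{E_n(x'y)}y,\qquad Q_e(x',y)=\frac{E_n(x'y)}{x'}.
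$$

Conversely, take any $(x',y)\in I_b^u\times I_a^s$ and define $E$, $z$, $z'$ by these formulas. If $|E|\ge r_0^2$, then $x=\lambda^{-n}x'$ and $y'=\lambda^{-n}y$. If $|E|<r_0^2$, then $|x|,|y'|\le r_0^2/\eps_0<\lambda^{-1}\eps_0$. In both cases $x\in\lambda^{-1}I_p^u$ and $y'\in\lambda^{-1}I_p^s$. By \eqref{markov}, $z\in R_a$ and $z'\in R_b$, and the points $Gz=Az$ and $G^{-1}z'=A^{-1}z'$ lie in $R_p$. The arc of the hyperbola between these two points also lies in $R_p$. By \eqref{key}, the flow takes time $n$ from $z$ to $z'$. So $z$ follows $e$.

Differentiation gives
$$
J=\frac{\eta E}u,\qquad U=\frac{(\eta-1)E}{y^2},\qquad W=\frac{(\eta-1)E}{x'^2}.
$$
If $|E|\ge r_0^2$, then $J=\lambda^{-n}$ and $U=W=0$. Otherwise all three are at most $r_0^2/\eps_0^2<\frac14$ in absolute value. This proves (1).

The function $\log|u|$ is uniformly Lipschitz in $(x',y)$, and hence so is $\log|E|$. So is $\log\eta$, because
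$$
\frac{d\log\eta}{d\log|u|}=\kappa\,\eta^2\,\mathsf D^2\Theta
$$
is bounded by Lemma \ref{delay}. This proves (2).

For $j=0$, (3) follows from (1). For $j\ge1$ write $G^jz=\pm z(E,v_j)$, so that $j=\int_{v_0}^{v_j}q\,dv$. Since $q(z)=1$, differentiating in $(x',y)$ gives
$$
q(G^jz)\,dv_j=dv_0-\Big(\int_{v_0}^{v_j}\mathsf Dq\,dv\Big)\,\eta\,d\log|u| .
$$
As $\mathsf Dq\le0$, the integral is at most $|\mathsf D\Theta|$ in absolute value, and $\eta|\mathsf D\Theta|\le1/\kappa$. Also $q\ge1$ and $\kappa v_0=\frac12\log|E|-\log|y|$. Thus $v_j$ is uniformly Lipschitz. Hence so are the logarithms of the absolute values of both coordinates of $G^jz$, which implies (3).
\end{proof}

\subsection{The coding and the Gibbs property}
Let $\mu$ be the $F$-invariant probability measure on $\Omega$ obtained from $\nu|\Lambda$ by taking itineraries.

\begin{prop}\label{coding}
\begin{enumerate}
\item There is a map $\pi:\Omega\to\Lambda$ such that the orbit of $\pi\omega$ follows $\omega$, and each point of $\Lambda\cap\mathcal X$ is the image of its itinerary. If $\omega_i=\tilde\omega_i$ for $|i|\le K$, then for $h\in\mathcal H^\rho$ and $0\le j<\tau(\omega_0)$,
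\begin{equation}\label{holder}
|h(G^j\pi\omega)-h(G^j\pi\tilde\omega)|\le C\|h\|\,2^{-\rho K}.
\end{equation}
\item The differential $dF$ preserves the cone $|dy|\le|dx|$, and on this cone it multiplies $|dx|$ by at least $3$.
\item There is a function $\Phi$ on $\Omega$ such that $|\Phi(\omega)-\Phi(\tilde\omega)|\le C2^{-K}$ whenever $K\ge0$ and $\omega_i=\tilde\omega_i$ for $|i|\le K$, and such that for all $\omega$ and $k\ge1$,
$$
C^{-1}\le\mu[\omega_0\dots\omega_{k-1}]\,\exp\Big(-\sum_{i<k}\Phi(F^i\omega)\Big)\le C .
$$
\end{enumerate}
\end{prop}

\begin{proof}
An orbit following a path $\omega$ is a solution of
$$
x_i=P_{\omega_i}(x_{i+1},y_i),\qquad y_{i+1}=Q_{\omega_i}(x_{i+1},y_i).
$$
By Lemma \ref{cross}(1), the right-hand side contracts the supremum norm by the factor $\frac12$. So there is a unique solution for each $\omega\in\Omega$, and this defines $\pi$. There is also a unique solution for each finite path $\omega_0\dots\omega_{k-1}$ with prescribed $y_0$ and $x_k$. For two solutions along the same finite path, the numbers $d_i=\max(|x_i-\tilde x_i|,|y_i-\tilde y_i|)$ satisfy $d_i\le\frac12\max(d_{i-1},d_{i+1})$ for $0<i<k$. Hence
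\begin{equation}\label{close}
d_i\le C2^{-\min(i,k-i)}.
\end{equation}
Together with Lemma \ref{cross}(3), this proves (1).

Let a tangent vector at the $i$-th point have slope $\beta_i\in[-1,1]$. From $dx_i=J\,dx_{i+1}+U\,dy_i$ and $dy_{i+1}=W\,dx_{i+1}+J\,dy_i$ we get
\begin{equation}\label{slope}
\frac{dx_i}{dx_{i+1}}=\frac J{1-U\beta_i}\in\Big(0,\frac13\Big],\qquad\beta_{i+1}=W+\frac{J^2\beta_i}{1-U\beta_i}.
\end{equation}
The second formula maps $[-1,1]$ into $[-\frac13,\frac13]$ and contracts by the factor $\frac19$. This proves (2).

Iterating \eqref{slope} from the infinite past defines a slope $\beta(\omega)$. Put $\Phi(\omega)=\log\big(J/(1-U\beta(\omega))\big)$, with $J$ and $U$ taken at index $0$. Consider two solutions along a common path of length $k$, with any initial slopes in $[-1,1]$. By \eqref{close} and Lemma \ref{cross}(2),
$$
|\beta_{i+1}-\tilde\beta_{i+1}|\le\tfrac19|\beta_i-\tilde\beta_i|+C2^{-\min(i,k-i)}.
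$$
So the slopes, and hence the values of $\log(J/(1-U\beta_i))$, differ by at most $C2^{-\min(i,k-i)}$. This gives the regularity of $\Phi$.

Finally, the set of points following $\omega_0\dots\omega_{k-1}$ is parametrized by $(x_k,y_0)$, which ranges over one of finitely many rectangles. Its Euclidean area is $\iint\frac{\partial x_0}{\partial x_k}\,dx_k\,dy_0$. The integrand is the product of the factors $J/(1-U\beta_i)$ with $\beta_0=0$. By the last estimate it is uniformly comparable to $\exp\sum_{i<k}\Phi(F^i\omega)$. Since $q=1$ on $\Lambda$, (3) follows.
\end{proof}

By Sinai's standard reduction, $\Phi$ is cohomologous, through a bounded function, to a one-sided potential with exponentially decaying variations. So $\mu$ is an invariant Gibbs measure for such a potential on a finitely primitive shift. We use the Ruelle--Perron--Frobenius theorem for these shifts (\cite[Chapter 2]{MU}, \cite{S2}). It states that the invariant Gibbs measure is unique, and that its transfer operator on $\Omega^+$ has the form
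$$
Lv(\omega)=\sum_eg(e\omega)v(e\omega),
$$
with $\log g$ uniformly Lipschitz on $1$-cylinders for a suitable symbolic metric. It also states that $L$ has a spectral gap on the space $\mathcal B$ of Lipschitz functions for this metric.

In particular, the usual distortion estimate $\|L^k(1_{[w]}v)\|_{\mathcal B}\le C\mu[w]\,\|v\|_{\mathcal B}$ holds for words $w$ of length $k\ge1$. Summing over $w$ gives
\begin{equation}\label{dist}
\|L^kv\|_{\mathcal B}\le C\int|v|\,d\mu\quad\text{if $v$ depends only on }\omega_0,\dots,\omega_{k-1}.
\end{equation}

We identify $(\T^2,\nu)$, up to null sets, with the tower $\{(\omega,j):0\le j<\tau(\omega_0)\}$. The measure on the tower is $\bar\tau^{-1}\mu\times\text{counting}$, where $\bar\tau=\int\tau\,d\mu$.

\section{Proof of Theorem \ref{main}: the tail of the return time}

Let $\ell_n(z)$ be the number of $j\in[1,n]$ with $G^jz\in\Lambda$. Up to a null set, $N_n=\{\ell_n=0\}$ is the disjoint union of the sets
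$$
N_n^p=\{z:G^jz\in R_p\text{ for }1\le j\le n\},\qquad p\in\Sigma.
$$

\begin{lem}\label{tail}
Put $c=\frac{2\kappa}{sZ}(c_+^{s+1}+c_-^{s+1})$. For $n\ge2$:
\begin{enumerate}
\item $\nu(N_n^p)=cn^{-s}+O(n^{-s-1}\log n)$ if $p\in\Sigma_0$, and $\nu(N_n^p)=O(\lambda^{-n})$ if $p\in\Sigma_1$;
\item $\mu(\tau>n)\le Cn^{-s-1}$;
\item if $p\in\Sigma_0$, $0<\eps<r_0$ and $z\in N_n^p$, then at most $C\eps^{-2}$ of the points $z,\dots,G^nz$ lie outside the ball $B(p,\eps)$; the set of $z\in N_n^p$ for which $z$ or $G^nz$ lies outside this ball has measure at most $C\eps^{-2}n^{-s-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
In a given quadrant, a branch of $\{xy=E\}$ meeting $R_p$ crosses it in time
$$
T(E)=\Theta(E)+\kappa^{-1}\log(1/|E|)+\text{const}.
$$
By \eqref{Et} and the invariance of $\nu$,
\begin{equation}\label{exact}
\nu(N_n^p)=\frac\kappa Z\sum_{\text{quadrants}}\int\big(T(E)-n+1\big)^+\,dE .
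\end{equation}
For $p\in\Sigma_1$ this is $O(\lambda^{-n})$. For $p\in\Sigma_0$, the integrand vanishes unless $|E|\le Cn^{-1/\alpha}=Cn^{-s-1}$. By Lemma \ref{delay}, replacing $T(E)+1$ by $c_\pm|E|^{-\alpha}$ costs $O(n^{-s-1}\log n)$. Since
$$
\int_0^\infty(c_\pm E^{-\alpha}-n)^+\,dE=s^{-1}c_\pm^{s+1}n^{-s},
$$
we obtain (1).

We have $\mu(\tau>n)=\bar\tau\,(\nu(N_n)-\nu(N_{n+1}))$. The corresponding integrands in \eqref{exact} differ by at most $1_{\{T>n-1\}}$, which gives (2).

Outside $B(p,\eps)$ we have $q\le C\eps^{-2\alpha}$. So each branch spends time at most $C\eps^{-2\alpha}\log(1/\eps)\le C\eps^{-2}$ in $(R_p\cup A^{-1}R_p)\setminus B(p,\eps)$. This, \eqref{Et} and the bound on $|E|$ give (3).
\end{proof}

\begin{rem}
The slow down in \cite{PSS} corresponds to $q_0=\text{const}\cdot|z|^{-2\alpha}$, for which \eqref{exact} gives the exponent $s=\frac1\alpha-1$. This is faster decay than is allowed by the lower bound stated in the March 2020 version of \cite{PSS}, so the two computations disagree. We use no estimate from that paper.
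\end{rem}

By Lemma \ref{tail}(2), for $K,n\ge0$,
\begin{equation}\label{tauK}
\mu(\tau_{K+1}\ge n)\le(K+1)\,\mu\Big(\tau\ge\frac n{K+1}\Big)\le C(K+1)^{s+2}(n+1)^{-s-1}.
\end{equation}
Splitting according to the time $i$ of the first return, and using \eqref{dist} with $k=1$, we also get
\begin{equation}\label{few}
\nu(1\le\ell_n\le K)\le C\sum_{i=1}^n\mu(\tau\ge i)\,\mu(\tau_K>n-i)\le C(K+1)^{s+2}n^{-s-1}.
\end{equation}

\section{Proof of Theorem \ref{main}: asymptotics of correlations}

Fix $0<\delta<\min(1,s)$. Define operators on $\mathcal B$ by
$$
\mathsf R_nv=L(1_{\{\tau=n\}}v),\qquad\mathsf T_nv=\sum_{k\ge0}L^k(1_{\{\tau_k=n\}}v).
$$
We need the following case of \cite[Theorem 1.1]{G1}, which extends \cite{S1}.

\begin{prop}\label{renewal}
Suppose that $\sum_{k>n}\|\mathsf R_k\|=O(n^{-s-1})$, that $1$ is a simple isolated eigenvalue of $L$, and that $I-\sum_n\zeta^n\mathsf R_n$ is invertible for all complex $\zeta\ne1$ with $|\zeta|\le1$. Then
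$$
\bar\tau\,\mathsf T_nv=(1+u_n)\int v\,d\mu+\Delta_nv,\qquad u_n=\frac1{\bar\tau}\sum_{k>n}\mu(\tau>k),
$$
where $\|\Delta_n\|$ is $O(n^{-s-1})$ if $s>1$, $O(n^{-2}\log n)$ if $s=1$, and $O(n^{-2s})$ if $s<1$.
\end{prop}

The first hypothesis follows from $\|\mathsf R_k\|\le C\mu(\tau=k)$ and Lemma \ref{tail}. The second is the spectral gap. For the third, we use the standard fact (see \cite{S1,G1}) that invertibility can fail only if $|\zeta|=1$ and $\zeta^\tau=v\circ F/v$ for a continuous function $v$ of modulus one. Evaluating at the loop with $\tau=1$ gives $\zeta=1$. So the proposition applies, and in all cases $\|\Delta_n\|\le C(n+1)^{-s-\delta}$.

\begin{lem}\label{conv}
Let $(\alpha_i)_{i\ge0}$ and $(B_i)_{i\ge0}$ satisfy $\sum\alpha_i=0$ and
$$
|\alpha_i|\le(i+1)^{-s-1},\qquad|B_i|\le(i+1)^{-s},\qquad|B_{i+1}-B_i|\le(i+1)^{-s-1}.
$$
Then $|\sum_{i\le n}\alpha_iB_{n-i}|\le Cn^{-s-\delta}$ for $n\ge1$.
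\end{lem}

\begin{proof}
The sum equals
$$
\sum_{i\le n/2}\alpha_i(B_{n-i}-B_n)-B_n\sum_{i>n/2}\alpha_i+\sum_{n/2<i\le n}\alpha_iB_{n-i}.
$$
The middle term is $O(n^{-2s})$. The other two are at most $Cn^{-s-1}\sum_{i\le n}(i+1)^{-s}$.
\end{proof}

\begin{lem}\label{range}
Let $h_1,h_2$ be functions on the tower with mean zero and $|h_1|,|h_2|\le1$. Suppose that $h_1(\omega,j)$ depends only on $j$ and $(\omega_i)_{i\ge-K}$, and that $h_2(\omega,j)$ depends only on $j$ and $(\omega_i)_{i\le K}$. Then
$$
\Big|\int_{\T^2\setminus N_n}(h_1\circ G^n)\,h_2\,d\nu\Big|\le C(K+1)^{2s+4}n^{-s-\delta}.
$$
\end{lem}

\begin{proof}
By martingale convergence we may assume that $h_2$ depends only on $j$ and $\omega_{-K'},\dots,\omega_K$, provided our bounds do not involve $K'$. By \eqref{few}, it suffices to estimate the integral $I$ over $\{\ell_n>2K\}$. Define functions on $\Omega^+$ by
\begin{align*}
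a_i&=L^{K'+K+1}\Big[\Big(\sum_{j<\tau}h_2(\cdot,j)\,1_{\{\tau_{K+1}-j=i\}}\Big)\circ F^{K'}\Big],\\
b_l(\omega)&=\sum_{j<\tau(\omega_K)}h_1(F^K\omega,j)\,1_{\{\tau_K(\omega)+j=l\}}.
\end{align*}
In each sum at most one term is non-zero. The function in square brackets depends only on the first $K'+K+1$ symbols. Hence \eqref{dist} and \eqref{tauK} give
\begin{equation}\label{ab}
\|a_i\|_{\mathcal B}+\|b_i\|_{L^1}\le C(K+1)^{s+2}(i+1)^{-s-1}.
\end{equation}

Cut an orbit segment with $\ell_n>2K$ at its returns number $K+1$ and $\ell_n-K$. If the three pieces have durations $i$, $k$ and $l$, summing over all possibilities gives
$$
I=\frac1{\bar\tau}\sum_{i+k+l=n}\int b_l\,\mathsf T_ka_i\,d\mu .
$$
Put $\alpha_i=\int a_i\,d\mu$ and $\beta_l=\int b_l\,d\mu$. Since $h_1$ and $h_2$ have mean zero, $\sum\alpha_i=\sum\beta_l=0$. By Proposition \ref{renewal},
$$
\bar\tau^2I=\sum_{i+l\le n}\alpha_i\beta_l+(\alpha*\beta*u)_n+\sum_{i+k+l=n}\int b_l\,\Delta_ka_i\,d\mu .
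$$
After division by $C(K+1)^{2s+4}$, Lemma \ref{conv} applies to the first term with $B_k=\sum_{l\le k}\beta_l=-\sum_{l>k}\beta_l$. It applies to the second term with the sequences $\alpha*\beta$ and $u$. By \eqref{ab}, the third term is bounded by the convolution of two sequences of order $(i+1)^{-s-1}$ and one of order $(k+1)^{-s-\delta}$. This convolution is of order $n^{-s-\delta}$.
\end{proof}

\begin{prop}\label{asym}
\begin{enumerate}
\item If $h_1,h_2\in\mathcal H^\rho$ have mean zero, then
$$
\Big|\int_{\T^2\setminus N_n}(h_1\circ G^n)\,h_2\,d\nu\Big|\le C\|h_1\|\|h_2\|\,n^{-s-\delta}.
$$
\item Let $\mathcal E_-$ and $\mathcal E_+$ be events determined by the rectangles visited at times $\le0$ and $\ge0$ respectively. Then
$$
|\nu(\mathcal E_-\cap G^{-n}\mathcal E_+)-\nu(\mathcal E_-)\nu(\mathcal E_+)|\le Cn^{-s}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal G_K$ be the $\sigma$-algebra on the tower generated by $j$ and $\omega_{-K},\dots,\omega_K$. For $h$ of mean zero, write $h=\sum_{K\ge0}h^{(K)}$, where $h^{(0)}=\mathbb E(h|\mathcal G_0)$ and $h^{(K)}=\mathbb E(h|\mathcal G_K)-\mathbb E(h|\mathcal G_{K-1})$. These functions have mean zero, and $\|h^{(K)}\|_\infty\le C\|h\|2^{-\rho K}$ by \eqref{holder}. Apply Lemma \ref{range} to each pair $h_1^{(K_1)},h_2^{(K_2)}$ with $K=\max(K_1,K_2)$, and sum. This proves (1).

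For (2), apply Lemma \ref{range} with $K=0$ to the centered indicators, and use $\nu(N_n)\le Cn^{-s}$.
\end{proof}

\section{Proof of Theorem \ref{main}: carrying the slow down map to a surface}

\subsection{The sphere}
The quotient $\T^2/\pm$ is a sphere, and it inherits a smooth structure away from the four points $p_i$. At each $p_i$ we take as a chart the map $\Psi$ of Lemma \ref{Psi}, extended by $\Psi(0)=0$.

Near $p_i$ we have $q=q_0$, so in this chart the image of $\nu$ is a constant multiple of $d\xi\,d\zeta$. Thus the image of $\nu$ is an area. The field \eqref{field} is Hamiltonian for the form $q\,dx\wedge dy$, with Hamiltonian $\kappa xy$. So $\Psi$ carries it to $\pm\kappa(\partial_\zeta H,-\partial_\xi H)$. For the first function in \eqref{model} this field is polynomial. For the second it is smooth off the origin and homogeneous of degree $1+\frac2s$.

Consequently $G$ induces an area preserving diffeomorphism $f_{S^2}$ of the sphere, with the smoothness claimed in Theorem \ref{main}.

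\subsection{Blowing up saddles}\label{blow}
We recall the construction of \cite{KL} in the form we need. On the cylinder $\R\times S^1$ with area $dt\,d\vartheta$, where $e=(\cos\vartheta,\sin\vartheta)$, consider the real analytic diffeomorphism
$$
\hat A(t,e)=\Big(t\,|Ae|^2,\ \frac{Ae}{|Ae|}\Big),\qquad A=\operatorname{diag}(\lambda,\lambda^{-1}).
$$
The map $\mathsf b(t,e)=\sqrt{2t}\,e$ takes $\{t>0\}$ onto $\R^2\setminus0$. It carries $dt\,d\vartheta$ to $dx\,dy$ and satisfies $\mathsf b\circ\hat A=A\circ\mathsf b$. Furthermore, $\hat A$ commutes with the involutions
$$
\iota_1(t,\vartheta)=(-t,-\vartheta),\qquad\iota_2(t,\vartheta)=(-t,\vartheta+\pi).
$$
In particular, $\hat A$ preserves area on the whole cylinder.

Call a fixed point of an area preserving map a \emph{linear saddle} if it has a chart in which the map is $A$ and the area is $dx\,dy$, up to a constant factor common to all such points. For small $\eps>0$ we have three operations.
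\begin{itemize}
\item \emph{A hole.} Remove a linear saddle and attach $[0,\eps)\times S^1$ by the map $\mathsf b$ on $\{t>0\}$.
\item \emph{A handle.} Remove two linear saddles and attach $(-\eps,\eps)\times S^1$. Use $\mathsf b$ on $\{t>0\}$ at the first point, and $\mathsf b\circ\iota_1$ on $\{t<0\}$ at the second. Since $\iota_1$ preserves orientation, an oriented surface stays oriented if the two charts are positively oriented.
\item \emph{A cross-cap.} Remove a linear saddle and attach the M\"obius band $((-\eps,\eps)\times S^1)/\iota_2$ by the map $\mathsf b$ on $\{t>0\}$.
\end{itemize}
Each operation replaces one or two points by a circle, and its gluing maps are analytic and preserve area. Near the new circle the old map agrees with $\hat A$, so it extends analytically across the circle. The area also extends, with a positive analytic density.

\begin{prop}\label{carry}
For a suitable $\Sigma_1$ there are an area preserving diffeomorphism $f$ of $(M,m)$, with the smoothness claimed in Theorem \ref{main}, and a smooth map $\Pi:\T^2\setminus\Sigma\to M$ such that:
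\begin{enumerate}
\item $\Pi$ is a double covering of the complement of four fixed points, denoted again by $p_i$, and of finitely many invariant circles;
\item $\Pi\circ G=f\circ\Pi$ and $\Pi_*\nu=m$;
\item $\|h\circ\Pi\|\le C\|h\|_\rho$ for $h\in C^\rho$;
\item $d(\Pi z,p_i)\le Cd(z,p_i)^{w}$ near $p_i$, where $w=2\min(w_1,w_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Each pair $\pm p\in\Sigma_1$ gives a linear saddle of $f_{S^2}$. By the classification of surfaces, finitely many of the above operations turn the sphere into a surface diffeomorphic to $M$. Take $\Sigma_1$ with exactly the required number of pairs.

By Moser's theorem, two areas on a compact connected manifold differ by a $C^\infty$ diffeomorphism; see \cite{BMPR} for non-orientable manifolds with boundary. This transfers the resulting map to $(M,m)$ and gives (1) and (2).

Near $\Sigma$, the map $\Pi$ is given in smooth charts by $\Psi$ or by $\mathsf b^{-1}(z)=(|z|^2/2,\,z/|z|)$. Hence $\|d\Pi(z)\|\le C/d(z,\Sigma)$. This proves the inequality required in (3) when $d(z,\tilde z)\le\frac12d(z,\Sigma)$. For other pairs it follows from the boundedness of $h$. Statement (4) follows from $\Psi(tz)=D_{t^2}\Psi(z)$.
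\end{proof}

\section{Completion of the proofs}

\subsection{Decay of correlations}
Let $h_1,h_2\in C^\rho$ have norm at most $1$, and put $g_j=h_j\circ\Pi-\bar h_j$. By Propositions \ref{asym}(1) and \ref{carry},
$$
\Cor_n(h_1,h_2)=\sum_{p\in\Sigma}\int_{N_n^p}(g_1\circ G^n)\,g_2\,d\nu+O(n^{-s-\delta}).
$$
The terms with $p\in\Sigma_1$ are exponentially small. For $p=p_i$, apply Lemma \ref{tail}(3) with $\eps=n^{-1/4}$. Off a subset of $N_n^p$ of measure $O(n^{-s-1/2})$, Proposition \ref{carry}(4) shows that the integrand equals
$$
\big(h_1(p_i)-\bar h_1\big)\big(h_2(p_i)-\bar h_2\big)+O(n^{-\rho w/4}).
$$
Lemma \ref{tail}(1) now gives Statement (3) of Theorem \ref{main}, after decreasing $\delta$. In particular, $(f,m)$ is mixing.

\subsection{Lyapunov exponents and the Bernoulli property}\label{lyap}
Let $\nu'$ be a $G$-invariant probability measure carried by $\mathcal X$. Almost every orbit visits $\Lambda$ with positive frequency, and $d\Pi$ and its inverse are bounded on $\Lambda$. By Proposition \ref{coding}(2), the top exponent of $(f,\Pi_*\nu')$ is positive almost everywhere. The two exponents add up to zero because $f$ preserves area. Taking $\nu'=\nu$ proves Statement (2).

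The same argument applies to $f_{S^2}$, which is isomorphic to $(f,m)$. By Pesin's theorem \cite{Pe,BP}, a mixing volume preserving $C^{1+\beta}$ diffeomorphism of a closed manifold with non-zero exponents is Bernoulli. This proves Statement (1).

\subsection{The Central Limit Theorem}
For $h\in\mathcal H^\rho$, let $h_k^+(z)$ and $h_k^-(z)$ be the supremum and the infimum of $h$ over the points of $\mathcal X$ which visit the same rectangles as $z$ at times $|j|\le k$. Put $\osc_kh=h_k^+-h_k^-$.

If $z$ visits $\Lambda$ at least $K+1$ times in each of $(-k,0]$ and $[1,k]$, then these rectangles determine its level in the tower and the symbols $\omega_{-K},\dots,\omega_K$. So \eqref{holder} gives
\begin{equation}\label{osc}
\osc_kh\le C\|h\|\big(2^{-\rho\ell_k}+2^{-\rho\ell_k\circ G^{-k}}\big).
\end{equation}
By Lemma \ref{tail}(1) and \eqref{few},
\begin{equation}\label{oscnu}
\int\osc_kh\,d\nu\le C\|h\|\,k^{-s}.
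\end{equation}

We use Ibragimov's theorem \cite[Theorem 18.6.3]{IL}. Let $(\xi_j)_{j\in\Z}$ be a stationary process with summable strong mixing coefficients, and let $h$ be a bounded measurable function of it with
$$
\sum_k\|h-\mathbb E(h|\xi_{-k},\dots,\xi_k)\|_{L^1}<\infty.
$$
Then the series for $\sigma^2$ converges and the normalized sums converge to $N(0,\sigma^2)$.

For $s>1$, Proposition \ref{asym}(2) and \eqref{oscnu} verify these hypotheses for the process of rectangles. For $s>2$ we have $\sum n|\Cor_n(h,h)|<\infty$, so $\|S_nh-n\bar h\|_{L^2}^2=n\sigma^2+O(1)$. Birkhoff sums are bounded in $L^2$ exactly for $L^2$ coboundaries. This proves Statement (4).

\subsection{Large deviations}
For the upper bound it suffices to estimate $\nu(S_nh>\eps n)$ for $h\in\mathcal H^\rho$ of mean zero. By \eqref{oscnu}, we can fix $k$ with $\int h_k^+\,d\nu<\eps/2$. Then $g=h_k^+-\int h_k^+\,d\nu$ has mean zero, depends on $2k+1$ rectangles, and satisfies $\{S_nh>\eps n\}\subset\{S_ng>\eps n/2\}$. By Proposition \ref{asym}(2), $\|S_lg\|_{L^2}^2\le Cl^{2-\delta}$.

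Fix an integer $D\ge s/\delta$. Divide $[0,n)$ into a fixed number $B$ of blocks of almost equal length. Call a block \emph{bad} if the average of $g\circ G^j$ over it exceeds $\eps/4$. By Chebyshev's inequality, a given block is bad with probability at most $Cn^{-\delta}$.

If $B$ is large in terms of $D$, $\eps$ and $\|g\|_\infty$, then $S_ng>\eps n/2$ forces at least $2D$ blocks to be bad. Among them, $D$ are pairwise non-adjacent. Applying Proposition \ref{asym}(2) $D-1$ times, we see that for large $n$ any given $D$ such blocks are all bad with probability at most
$$
(Cn^{-\delta})^D+C\,(n/B-2k-1)^{-s}\le Cn^{-s}.
$$
There are at most $B^D$ choices of blocks, and the upper bound follows.

Now let $h\in C^\rho$ with $|h(p_i)-\bar h|>\eps$. By Lemma \ref{tail}(3), the averages $\frac1nS_n(h\circ\Pi)$ tend to $h(p_i)$ uniformly on $N_n^{p_i}$. So $\LD_n(h,\eps)\ge\nu(N_n^{p_i})\ge\frac c2n^{-s}$ for large $n$. This proves Statement (5).

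\subsection{The measure of maximal entropy}
The following lemma is also used for Theorem \ref{expo}.

\begin{lem}\label{chain}
Let $\nu_0$ be an invariant measure on $\mathcal X$ for which the process of rectangles is a primitive Markov chain. Suppose that there is $\theta<1$ with $\int\osc_kh\,d\nu_0\le C\|h\|\theta^k$ for all $h\in\mathcal H^\rho$. Then functions in $\mathcal H^\rho$ have exponential decay of correlations of all orders, satisfy the CLT, and have exponentially small large deviations.
\end{lem}

\begin{proof}
In a multiple correlation whose minimal time gap is $n$, replace each observable $h$ by $h_k^+$ with $k=\lfloor n/3\rfloor$. The error is $O(\theta^k)$. The new factors depend on blocks of symbols separated by at least $n/3$ steps. By the Markov property and the exponential convergence of the chain, they are independent up to an exponentially small error.

The CLT follows from Ibragimov's theorem. For large deviations, choose $k$ with $\int\osc_kh\,d\nu_0<\eps/2$, and apply the exponential bounds for finite Markov chains to $h_k^-\le h\le h_k^+$.
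\end{proof}

By Proposition \ref{coding}(1), a point of $\mathcal X$ is determined by its sequence of rectangles. Conversely, take an admissible sequence in which every rectangle occurs infinitely often in both directions. Some orbit follows it, again by Proposition \ref{coding}(1). This orbit cannot touch the side of a rectangle, since it would then converge to $z_0$ in one time direction. So it lies in $\mathcal X$.

Hence the Parry measure defines an invariant measure $\nu_0$ on $\mathcal X$ of entropy $\log\lambda$. Ergodic measures of positive entropy are carried by $\mathcal X$, and the Parry measure is the unique MME of the subshift. So $\nu_0$ is the unique MME of $G$.

An ergodic measure of $f$ with positive entropy gives no mass to the points $p_i$ or to the invariant circles. It therefore lifts through the double covering $\Pi$ to a $G$-invariant measure of the same entropy. Thus $\Pi_*\nu_0$ is the unique MME of $f$. It is Bernoulli as a factor of a mixing Markov shift \cite{Or}, and it has non-zero exponents by Section \ref{lyap}.

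From every state, the Parry chain is in $\Lambda$ after a fixed number of steps with probability bounded below. So $\int2^{-\rho\ell_k}\,d\nu_0$ decays exponentially. By \eqref{osc}, Lemma \ref{chain} applies. This proves Statement (6) and completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{expo}}
For the torus itself the automorphism $A$ will do. Every other surface in the statement is obtained from the torus by adding handles, cross-caps and holes. Indeed, adding $g-1$ handles gives the orientable surface of genus $g$, and adding $k\ge1$ cross-caps gives the non-orientable surface of Euler characteristic $-k$.

Take $G=A$, with no slow down and no quotient. Let $\Sigma$ be a set of fixed points of the required cardinality, and apply the operations of Section \ref{blow} at these points. The result is a real analytic diffeomorphism of an analytic surface which preserves an analytic area. Moser's theorem transfers it to $(M,m)$, which proves (1).

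We obtain a diffeomorphism $\Pi$ of $\T^2\setminus\Sigma$ onto the complement of finitely many invariant circles. It conjugates $A$ to $f$ and carries Lebesgue measure to $m$. As before, $\|h\circ\Pi\|\le C\|h\|_\rho$. So $(f,m)$ is Bernoulli. By recurrence to compact subsets of $\T^2\setminus\Sigma$, its exponents are $\pm\log\lambda$. The circles carry no entropy, so $m$ is the unique MME. This proves (2) and (5).

For $A$, the points which visit the same rectangles at times $|j|\le k$ form a set of diameter at most $C\lambda^{-k}$. Hence, for $h\in\mathcal H^\rho$,
$$
\int\osc_kh\,dx\,dy\le C\|h\|\,\lambda^{-\rho k}\int d(z,\Sigma)^{-\rho}\,dx\,dy\le C\|h\|\,\lambda^{-\rho k}.
$$
Lemma \ref{chain}, applied to Lebesgue measure, gives (3) and (4). \qed

\subsection{Proof of Proposition \ref{five}}
Passing to a power of $f$, we may assume that the point is fixed. We may also assume that, in suitable coordinates $(\xi,\zeta)$, its differential is either a rotation or $(\xi,\zeta)\mapsto(\xi+\zeta,\zeta)$. For a small fixed $\eps$, let
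$$
B_n=\{|\xi|\le\eps n^{-2},\ |\zeta|\le\eps n^{-3}\}.
$$
While an orbit stays within $O(\eps n^{-2})$ of the origin, the nonlinear terms contribute $O(\eps^2n^{-4})$ at each step. By induction, in the parabolic case the first $n$ iterates of $B_n$ satisfy $|\zeta|\le2\eps n^{-3}$ and $|\xi|\le4\eps n^{-2}$. In the case of a rotation they stay in the ball of radius $4\eps n^{-2}$.

Fix a smooth function $h_1$ which equals $1$ near the fixed point and has $\bar h_1\le\frac12$. Take $h_2\ge0$ supported in $B_n$, with $\bar h_2\ge C^{-1}n^{-5}$ and $\|h_2\|_\rho\le Cn^{3\rho}$. For large $n$,
$$
\Cor_n(h_1,h_2)=(1-\bar h_1)\,\bar h_2\ge\tfrac12C^{-1}n^{-5}.
$$
Hence $s\le5+3\rho$ for every $\rho>0$, and so $s\le5$. \qed

\begin{thebibliography}{99}
\bibitem{AW} R. Adler, B. Weiss, \emph{Similarity of automorphisms of the torus}, Mem. Amer. Math. Soc. 98 (1970).
\bibitem{AK} D. Anosov, A. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
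\bibitem{BP} L. Barreira, Y. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge Univ. Press, 2007.
\bibitem{BT} P. Berger, D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).
\bibitem{BFK} M. Brin, J. Feldman, A. Katok, \emph{Bernoulli diffeomorphisms and group extensions of dynamical systems with non-zero characteristic exponents}, Ann. of Math. 113 (1981).
\bibitem{Br} H. Bruin, \emph{On volume preserving almost Anosov flows}, arXiv:1908.05675.
\bibitem{BMT} H. Bruin, I. Melbourne, D. Terhesiu, \emph{Sharp polynomial bounds on decay of correlations for multidimensional nonuniformly hyperbolic systems and billiards}, arXiv:1811.07775.
\bibitem{BrT} H. Bruin, D. Terhesiu, \emph{Regular variation and rates of mixing for infinite measure preserving almost Anosov diffeomorphisms}, arXiv:1707.09221.
\bibitem{BMPR} M. Bruveris, P. Michor, A. Parusi\'nski, A. Rainer, \emph{Moser's theorem on manifolds with corners}, Proc. Amer. Math. Soc. 146 (2018).
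\bibitem{DKR} D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, \emph{Exponential mixing implies Bernoulli}, arXiv:2106.03147.
\bibitem{DP} D. Dolgopyat, Y. Pesin, \emph{Every compact manifold carries a completely hyperbolic diffeomorphism}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{EL} P. Eslami, C. Liverani, \emph{Mixing rates for symplectic almost Anosov maps}, Nonlinearity 34 (2021).
\bibitem{GK} M. Gerber, A. Katok, \emph{Smooth models of Thurston's pseudo-Anosov maps}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{G1} S. Gou\"ezel, \emph{Sharp polynomial estimates for the decay of correlations}, Israel J. Math. 139 (2004).
\bibitem{G2} S. Gou\"ezel, \emph{Berry--Esseen theorem and local limit theorem for non uniformly expanding maps}, Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005).
\bibitem{IL} I. Ibragimov, Yu. Linnik, \emph{Independent and Stationary Sequences of Random Variables}, Wolters-Noordhoff, 1971.
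\bibitem{JZ} N. Jiang, W. Zhang, \emph{A smooth autonomous flow with exponential mixing on the three-torus}, arXiv:2610.15717.
\bibitem{K} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).
\bibitem{KL} A. Katok, J. Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).
\bibitem{LM} C. Liverani, M. Martens, \emph{Convergence to equilibrium for intermittent symplectic maps}, Comm. Math. Phys. 260 (2005).
\bibitem{MU} R. D. Mauldin, M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Univ. Press, 2003.
\bibitem{Me} I. Melbourne, \emph{Large and moderate deviations for slowly mixing dynamical systems}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem{Or} D. Ornstein, \emph{Ergodic Theory, Randomness, and Dynamical Systems}, Yale Univ. Press, 1974.
\bibitem{Ou} H. Ounesli, \emph{Exponential mixing via invariant foliations and relatively Anosov homeomorphisms}, arXiv:2607.29391.
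\bibitem{PY} J. Palis, J.-C. Yoccoz, \emph{Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles}, Publ. Math. IH\'ES 110 (2009).
\bibitem{Pe} Y. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).
\bibitem{PSS} Y. Pesin, S. Senti, F. Shahidi, \emph{Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous}, arXiv:2003.08503.
\bibitem{S1} O. Sarig, \emph{Subexponential decay of correlations}, Invent. Math. 150 (2002).
\bibitem{S2} O. Sarig, \emph{Existence of Gibbs measures for countable Markov shifts}, Proc. Amer. Math. Soc. 131 (2003).
\bibitem{V} D. Veconi, \emph{Polynomial decay of correlations of pseudo-Anosov diffeomorphisms}, arXiv:2504.08162.
\end{thebibliography}

\end{document}
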